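\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\N}{{\mathbb{N}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\ol}{\overline}
\newcommand{\ep}{\varepsilon}
\newcommand{\Cred}{C^*_{\mathrm{red}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Mult}{Mult}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
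\numberwithin{equation}{section}

\begin{document}

\title[Classification of reduced graph C*-algebras]{Classification of purely infinite simple reduced C*-algebras of separated graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a Kirchberg--Phillips theorem for a class of non-nuclear
C*-algebras. Purely infinite simple reduced amalgamated free products of
finite-dimensional C*-algebras, whose von Neumann completions are
non-injective type III factors, are classified by their K-theory together with
this factor. For the purely infinite simple reduced C*-algebras of one-relator
separated graphs, the invariant reduces to the pointed $K_0$-group and one
rational number. The classification is spatial and has a tracial counterpart.
In particular, every automorphism of the free group factor $L(\F_n)$,
$2\le n<\infty$, is an inner perturbation of an automorphism of $C^*_r(\F_n)$.
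\end{abstract}
\maketitle

\section{Introduction}

A separated graph $(E,C)$ is a directed graph $E$ with a partition $C_v$ of the
edges leaving each vertex $v$. Its reduced C*-algebra $\Cred(E,C)$, defined by
Ara and Goodearl \cite{AG}, is a reduced amalgamated free product of ordinary
graph C*-algebras. An ordinary graph C*-algebra which is unital, purely
infinite and simple is determined by its K-theory, by the Kirchberg--Phillips
theorem (see \cite{Ro}). Ara \cite{Ara} found a large family of separated
graphs for which $\Cred(E,C)$ is purely infinite simple. These algebras are not
nuclear, so that theorem does not apply to them. In this paper we classify
them.

\medskip

We first recall the family. Let $\mathbf r=(r_1,\dots,r_n)$ and
$\mathbf s=(s_1,\dots,s_n)$ be vectors of non-negative integers with
$r_i+s_i>0$ for all $i$. The \emph{one-relator separated graph} of the
presentation
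$$\Big\langle a_1,\dots,a_n \Bigm| \sum r_ia_i=\sum s_ia_i\Big\rangle$$
has vertices $v,w_1,\dots,w_n$, and $C=C_v=\{X,Y\}$. The set $X$ consists of
$s_i$ edges from $v$ to $w_i$ for each $i$, and $Y$ consists of $r_i$ such
edges. Put $M=\sum r_i$ and $N=\sum s_i$, and suppose that $2\le M\le N$. The
main theorem of \cite{Ara} says that $\Cred(E,C)$ is purely infinite simple
exactly when
\begin{equation}\label{eq:pi}
2\le M<N\quad\text{and}\quad r_is_i>0\ \text{ for some } i .
\end{equation}
In this case $K_1$ vanishes, $K_0$ is $\Z^n/\Z(\mathbf s-\mathbf r)$, and the
class of the unit is $\mathbf r+(1,\dots,1)$. We put $\lambda(E,C)=M/N$.

\begin{theorem}\label{thm:graphs}
Let $(E,C)$ and $(F,D)$ be one-relator separated graphs satisfying
\eqref{eq:pi}. Then $\Cred(E,C)\cong\Cred(F,D)$ if and only if
$\lambda(E,C)=\lambda(F,D)$ and
$$\big(K_0(\Cred(E,C)),[1]\big)\cong\big(K_0(\Cred(F,D)),[1]\big).$$
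\end{theorem}

The number $\lambda$ cannot be read from K-theory. For instance, the
presentations $\langle a\mid ma=(m+1)a\rangle$, $m\ge2$, give pairwise
non-isomorphic algebras with trivial K-theory. More generally, McClanahan's
algebras $U^{\rm nc}_{(m,n),{\rm red}}$ \cite{McC}, $2\le m<n$, remember the
pair $(m,n)$ (Corollary \ref{cor:mn}).

\medskip

Theorem \ref{thm:graphs} is a case of a general result. By a \emph{finite
amalgam} we mean a reduced amalgamated free product
$(A,\Phi)=\ast_{A_0}(A_i,\Phi_i)$ of finitely many finite-dimensional
C*-algebras, with respect to faithful conditional expectations. The reduced
C*-algebra of any finite separated graph without loops of length one is of this
form. The \emph{completion} of $A$ is the corresponding amalgamated free product
$\cM$ of von Neumann algebras, and that of a corner $eAe$ is $e\cM e$.

\begin{theorem}\label{thm:main}
Let $A$ and $B$ be full corners of finite amalgams, with completions $\cM$ and
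$\cN$. Assume one of the following:
\begin{enumerate}
\item[(a)] $\cM,\cN$ are type {\rm III} factors, and $A,B$ are purely infinite
simple;
\item[(b)] $\cM,\cN$ are type ${\rm II}_1$ factors, and $A,B$ have strict
comparison with respect to their traces.
\end{enumerate}
Let $\theta\colon\cM\to\cN$ be an isomorphism, and let
$\gamma\colon K_*(A)\to K_*(B)$ be an isomorphism which preserves $[1]$ and, in
case {\rm(b)}, the trace. Then there is a unitary $u\in\cN$ such that
$\Ad u\circ\theta$ maps $A$ onto $B$ and induces $\gamma$.

Conversely, if $\cM$ is not injective, every isomorphism $A\to B$ extends to an
isomorphism $\cM\to\cN$.
\end{theorem}

For a graph satisfying \eqref{eq:pi}, the completion turns out to be the free
Araki--Woods factor of type ${\rm III}_{\lambda(E,C)}$. This is where the extra
invariant comes from. Case (b) has a consequence for free groups: the natural
map $\Aut(C^*_r(\F_n))\to\Out(L(\F_n))$ is surjective for $2\le n<\infty$
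(Corollary \ref{cor:free}).

\medskip

Isomorphism theorems for non-nuclear reduced free products are recent.
Hirshberg and Phillips \cite{HP} showed that certain infinite free products
absorb nuclear free factors. Elliott, Li and Niu \cite{ELN} classified free
products of nuclear C*-algebras by the Elliott invariant, after adjoining a
fixed free factor. Building on the isomorphism of the free group factors
\cite{OAI}, Shlyakhtenko \cite{Sh26} proved that the C*-algebra of a
semicircular $n$-tuple is independent of $n\ge2$. In those results nothing
beyond K-theory and traces distinguishes the algebras. Theorem \ref{thm:main}
reaches purely infinite algebras, where a further invariant is needed, and it
describes the position of $A$ inside $\cM$. We do not use the results just
quoted. For UHF algebras, a spatial statement of this kind goes back to Powers
\cite{Po}.

The proof rests on the fact that the inclusion $A\subseteq\cM$ becomes almost
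nuclear, in norm, when it is compressed by any sufficiently small projection of
$\cM$. This property is a relative of the Akemann--Ostrand property used in
\cite{Oz}, and we establish it by an entropy argument. It lets us use the
extension-theoretic method of Schafhauser \cite{Sch1,Sch2} and of
\cite{CGSTW}, although none of the *-homomorphisms we classify is nuclear.

\medskip

The paper is organized as follows. Section \ref{sect:prelim} collects the tools
that we quote. In Section \ref{sect:nuc} we isolate the property above, and show
that it forces isomorphisms to extend to the completions. Section
\ref{sect:conj} contains the abstract classification result (Theorem
\ref{thm:conj}). In Section \ref{sect:amalgams} we verify its hypotheses for
finite amalgams and prove Theorem \ref{thm:main}. Theorem \ref{thm:graphs} is
proved in Section \ref{sect:graphs}, and Section \ref{sect:finite} gives the
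application to free groups.

\section{Preliminaries}\label{sect:prelim}

The letter $\cM$ always denotes a von Neumann algebra with separable predual,
and $\phi$ is a faithful normal state on it. The norm
$\|x\|_\phi=\phi(x^*x+xx^*)^{1/2}$ gives the *-strong topology on bounded sets,
and the unitary group is complete for it. We write $\precsim$ for Cuntz
subequivalence. In an amalgamated free product, a \emph{reduced word} is a
non-empty product of letters from the kernels of the expectations, with adjacent
letters from different factors.

We abbreviate (unital) completely positive to (u.)c.p. A c.p.\ map is
\emph{nuclear} if it is a point-norm limit of maps that factor, by c.p.\ maps,
through finite-dimensional C*-algebras. For maps into a von Neumann algebra,
\emph{weak nuclearity} is defined with point-ultraweak limits. We use the
following facts from \cite[Chapters 2 and 3]{BO}. A c.p.\ map $A\to B$ is
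nuclear if and only if it is weakly nuclear as a map into $B^{**}$. A c.p.\ map
$\Psi\colon A\to\cN$ is weakly nuclear if and only if
$a\otimes c\mapsto\Psi(a)c$ extends to a c.p.\ map on $A\otimes_{\min}\cN'$. In
particular, a c.p.\ summand of a weakly nuclear map is weakly nuclear.

Let $A\subseteq B(H)$ be unital and exact. We call a c.p.\ map on $A$
\emph{extendible} if it has a c.p.\ extension to $B(H)$ with the same codomain.
Extendible maps are nuclear, by exactness. Maps that factor through a
finite-dimensional algebra are extendible, by Arveson's theorem. The extendible
maps $A\to\cM$ of norm at most a given constant form a point-ultraweakly compact
set.

\medskip

If $I$ is an ideal of a C*-algebra $D$, a c.p.\ map $\psi\colon A\to D$ is
\emph{$I$-nuclear} if $x^*\psi(\cdot)x\colon A\to I$ is nuclear for each
$x\in I$. The extension $I\subseteq D$ is \emph{purely large} if, for each
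$e\in D\setminus I$, the algebra $\ol{eIe^*}$ contains a stable subalgebra that
is full in $I$. Two *-homomorphisms $\psi,\varphi\colon A\to D$ that agree
modulo $I$ define a class $[\psi,\varphi]\in KK(A,I)$. The next statement
collects known results.

\begin{theorem}\label{thm:KK}
Let $A$ be separable and exact and satisfy the UCT, and let $I$ be separable and
stable. Let $\theta\colon A\to\Mult(I)/I$ be a *-homomorphism whose unital
extension to the forced unitization of $A$ is injective and defines a purely
large extension.
\begin{enumerate}
\item If $\theta$ has an $I$-nuclear contractive c.p.\ lift and $[\theta]=0$ in
$KK^1(A,I)$, then $\theta$ lifts to an $I$-nuclear *-homomorphism
$A\to\Mult(I)$.
\item Given such a *-homomorphism $\varphi$ and $\beta\in KK(A,I)$, there is
another one, $\psi$, with $[\psi,\varphi]=\beta$.
\item If $\psi,\varphi$ are two such *-homomorphisms and $[\psi,\varphi]=0$,
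then they are approximately unitarily equivalent by unitaries in $1+I$.
\end{enumerate}
\end{theorem}

Indeed, under the UCT the groups $KK^*(A,I)$ agree with their nuclear versions
\cite{Sk}. By the Elliott--Kucerovsky theorem \cite{EK}, in the non-unital form
of \cite{Ga}, the extension $\theta$ and its *-homomorphic lifts are nuclearly
absorbing. Parts (1) and (2) are the standard consequences of absorption, see
\cite[Section 2]{Sch1} and \cite[Section 2]{Sch2}. Part (3) is the case of
nuclear $KK$-theory in Szab\'o's uniqueness theorem \cite[Theorem C]{Sz}.

For non-separable $D$, the group $KK^*(A,D)$ is the inductive limit over the
separable subalgebras of $D$. The UCT and the six-term sequence of a semisplit
extension remain valid, see \cite{CGSTW}.

\section{Nuclearity modulo a von Neumann algebra}\label{sect:nuc}

\begin{definition}\label{def:nuc}
Let $A$ be a separable, exact, unital, weakly dense C*-subalgebra of $\cM$. We
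say that $A$ is \emph{nuclear modulo $\cM$} if the following hold.
\begin{enumerate}
\item[(N1)] There are u.c.p.\ maps $P_n\colon\cM\to A$ such that
$P_n(a)\to a$ in norm for $a\in A$, and $P_n(x)\to x$ *-strongly for $x\in\cM$.
\item[(N2)] For each finite $F\subseteq A$ and $\ep>0$ there is $\delta>0$ such
that, for every contraction $x\in\cM$ with $\|x\|_\phi<\delta$, some extendible
map $\Theta\colon A\to\cM$ satisfies $\|\Theta(a)-x^*ax\|\le\ep$ for $a\in F$.
\end{enumerate}
\end{definition}

The definition does not depend on $\phi$. It passes to the corners
$eAe\subseteq e\cM e$, by compressing the maps and renormalizing $eP_n(\cdot)e$.
It is enough to check (N2) for projections: if $p$ is the spectral projection of
$xx^*$ for $(c^2,1]$, then $\|x-px\|\le c$ and
$\phi(p)\le c^{-2}\|x\|_\phi^2$.

Recall that a c.p.\ map $\Psi$ between von Neumann algebras is the sum of a
normal c.p.\ map $\Psi_{\rm n}$ and a singular c.p.\ map $\Psi_{\rm s}$.

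\begin{lemma}\label{lem:transfer}
Let $A$ and $B$ be nuclear modulo $\cM$.
\begin{enumerate}
\item If $\Psi$ is a singular c.p.\ map from $\cM$ to a von Neumann algebra,
then $\Psi|_A$ is weakly nuclear.
\item If $\Psi$ is a c.p.\ map from $\cM$ to a C*-algebra and $\Psi|_B$ is
nuclear, then $\Psi|_A$ is nuclear.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $f_1,\dots,f_k$ be normal states on the codomain. The functional
$\sum f_i\Psi$ is singular, so it vanishes on $1-p$ for projections $p$ with
$\phi(p)$ arbitrarily small. For such $p$ we have $f_i\Psi(a)=f_i\Psi(pap)$. By
(N2), this is close to $f_i\Psi\Theta(a)$ on a given finite set, with $\Theta$
nuclear.

(2) Regard $\Psi$ as a map into the bidual. The summand $\Psi_{\rm n}|_B$ is
weakly nuclear. Let $P_k\colon\cM\to B$ be as in (N1). By normality,
$\Psi_{\rm n}$ is the point-ultraweak limit of the maps $\Psi_{\rm n}P_k$, so it
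is weakly nuclear on all of $\cM$. Now apply (1) to $\Psi_{\rm s}$.
\end{proof}

\begin{proposition}\label{prop:rigid}
Let $A$ and $B$ be nuclear modulo factors $\cM$ and $\cN$ respectively, and
assume that $\cM$ is not injective. Then every isomorphism $A\to B$ extends to
an isomorphism $\cM\to\cN$.
\end{proposition}

\begin{proof}
Let $\pi\colon B\to A\subseteq\cM$ be the inverse isomorphism. Two factor
representations are either quasi-equivalent or disjoint. So we must rule out
that $\pi$ is disjoint from the inclusion $B\subseteq\cN$. Suppose that it is.

Let $\Psi\colon\cN\to\cM$ be a point-ultraweak cluster point of the maps
$\pi P_n$, so that $\Psi|_B=\pi$. If $f$ is a normal state on $\cM$, then
$f\Psi_{\rm n}|_B$ is normal for $\cN$ and is dominated by $f\pi$. Hence it is
zero. Thus $\Psi$ is singular, and $\pi$ is weakly nuclear by Lemma
\ref{lem:transfer}(1). The product map is therefore continuous on
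$A\otimes_{\min}\cM'$. Exact C*-algebras are locally reflexive, so it is also
continuous on $\cM\otimes_{\min}\cM'$ (see \cite[Chapter 9]{BO}). Then $\cM$ is
injective, a contradiction.
\end{proof}

\section{A conjugacy theorem}\label{sect:conj}

In this section $\cM$ is a factor of type III or ${\rm II}_1$. In the second
case $\phi$ is the trace $\tau$, and $d_\tau(x)$ denotes the trace of the
support of a positive matrix $x$ over $\cM$.

\begin{definition}
A subalgebra $B\subseteq\cM$ is \emph{admissible} if it is nuclear modulo $\cM$,
satisfies the UCT, and has the following property. In type III, $B$ is purely
infinite simple. In type ${\rm II}_1$, $B$ has strict comparison with respect to
$\tau$: if $a,b$ are positive matrices over $B$ with $d_\tau(a)<d_\tau(b)$, then
$a\precsim b$ over $B$.
\end{definition}

A homomorphism $K_*(A)\to K_*(B)$, or an element of $KK(A,B)$, will be called
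\emph{normalized} if it preserves $[1]$ and, in type ${\rm II}_1$, the trace.

\begin{theorem}\label{thm:conj}
Let $A,B\subseteq\cM$ be admissible, and let $\gamma\colon K_*(A)\to K_*(B)$ be
a normalized isomorphism. Then there is a unitary $v\in\cM$ such that $vAv^*=B$
and $\Ad v$ induces $\gamma$.
\end{theorem}

We shall first lift $A$ to an algebra of convergent sequences in $B$, and then
make the lift constant. Fix a free ultrafilter $\omega$ on $\N$, and denote norm
ultrapowers by a subscript $\omega$. Let $D_0=B$, and let $q\colon D_0\to\cM$ be
the inclusion. Define inductively
$$D_{k+1}=\{(d_n)\in(D_k)_\omega : q(d_n)\text{ converges *-strongly along }
\omega\},$$
and let $q\colon D_{k+1}\to\cM$ be the limit map. Its kernel $J_{k+1}$ is a
hereditary subalgebra of $(D_k)_\omega$. We write $D_k(B)$ and $J_k(B)$ when $B$
has to be specified.

The elements of $D_k$ are represented by families in $B$ with $k$ indices. Thus
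$D_k$ lies in the $k$-fold iterated norm ultrapower $\cM_{(k)}$ of $\cM$. Let
$j\colon B\to D_k$ be the constant embedding. Let $\pi_i\colon D_1\to D_k$ regard
a sequence as a function of the $i$th index only, the first index being the
outermost. Define $\pi_{12},\pi_{13},\pi_{23}\colon D_2\to D_3$ in the same way.
All these maps commute with $q$. The formula $s(x)=(P_n(x))_n$ defines a u.c.p.\
section $s\colon\cM\to D_1$ with $s|_B=j$. So for $k\ge1$ the extension
$0\to J_k\to D_k\to\cM\to0$ is semisplit, and we have a natural exact sequence
\begin{multline}\label{eq:six}
KK^1(A,\cM)\xrightarrow{\ \partial\ }KK(A,J_k)\to KK(A,D_k)\\
\to KK(A,\cM)\xrightarrow{\ \partial\ }KK^1(A,J_k).
\end{multline}

\begin{lemma}\label{lem:Jnuc}
Let $A$ and $B\subseteq B'$ be admissible.
\begin{enumerate}
\item If a c.p.\ map $\varphi\colon A\to D_1(B)$ is $J_1(B)$-nuclear, then each
$\pi_i\varphi\colon A\to D_k(B')$ is $J_k(B')$-nuclear.
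\item The maps $j\colon B\to D_1(B)$ and $s|_A\colon A\to D_1(B)$ are
$J_1(B)$-nuclear.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that the identity of $D_k$ is a point-norm limit of restrictions
of u.c.p.\ maps $\cM_{(k)}\to D_k$. For $k=0$ this is (N1). Assume it for $k$.
Applying it in each coordinate, we get a u.c.p.\ map
$\cM_{(k+1)}\to(D_k)_\omega$ that fixes a given finite subset of $D_{k+1}$. Let
$w\colon(D_k)_\omega\to\cM$ be the ultraweak limit of the $q(d_n)$. Compose the
first map with
$$y\mapsto h^{1/2}yh^{1/2}+(1-h)^{1/2}\,\pi_1sw(y)\,(1-h)^{1/2},$$
where $h$ runs through an approximate unit of $J_{k+1}$ that is quasicentral in
$D_{k+1}$. This proves the assertion. Consequently, a c.p.\ map into $J_k$ is
nuclear as soon as it is nuclear as a map into $\cM_{(k)}$.

(1) Fix $\ep>0$ and a finite set $F\subseteq A$ containing $1$. Write
$\varphi(a)=(\varphi_n(a))_n$ for $a\in F$. Call a contraction $x\in\cM$
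\emph{$n$-good} if some extendible $\Theta\colon A\to\cM$ satisfies
$\|\Theta(a)-x^*\varphi_n(a)x\|\le\ep$ for $a\in F$. By compactness, the
$n$-good elements form a *-strongly closed set. Let $\delta_n$ be the infimum of
$\|x\|_\phi$ over the contractions that are not $n$-good.

Suppose that $\lim_\omega\delta_n=0$. By Kaplansky's theorem there is
$x=(x_n)\in J_1(B)$ such that almost no $x_n$ is $n$-good. But
$x^*\varphi(\cdot)x$ is within $\ep/2$ on $F$ of a map that factors through a
matrix algebra, and c.p.\ maps from matrix algebras to $B_\omega$ lift. So
almost every $x_n$ is $n$-good, a contradiction.

Hence $\lim_\omega\delta_n>0$. If $x\in J_k(B')$ is a contraction, its
coordinate at $(n_1,\dots,n_k)$ is then $n_i$-good for almost all indices. The
corresponding maps $\Theta$ are uniformly bounded, since $1\in F$. They define
an extendible map $A\to\cM_{(k)}$ within $\ep$ of $x^*\pi_i\varphi(\cdot)x$ on
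$F$. This proves (1).

(2) For $j$, the inequality $\lim_\omega\delta_n>0$ is (N2), and we conclude as
before. For $s|_A$, apply Lemma \ref{lem:transfer}(2) to $x^*s(\cdot)x$, with
$x\in J_1(B)$.
\end{proof}

\begin{lemma}\label{lem:comp}
Let $k\ge1$. If $x\in M_2(J_k)$ and $e\in M_2(D_k)\setminus M_2(J_k)$ are
positive, then $x\precsim e$ in $M_2(D_k)$.
\end{lemma}

\begin{proof}
We suppress $M_2$ from the notation. For positive $x,e\in D_k$, write $x\prec e$
if $q(e)\ne0$ (in type III), or if $d_\tau(q(x))<d_\tau(q(e))$ (in type
${\rm II}_1$). We show by induction that $x\prec e$ implies $x\precsim e$ in
$D_k$. For $k=0$ this is part of admissibility. Assume it for $k$, and let
$x=(x_n)\prec e=(e_n)$ in $D_{k+1}$.

Suppose first that $x\in J_{k+1}$, and fix $\ep>0$. Choose $c>0$ with
$q((e-c)_+)\ne0$, and let $H_n$ be the hereditary subalgebra of $D_k$ generated
by $(e_n-c)_+$. In type ${\rm II}_1$ put $f_n=(e_n-c)_+$. In type III, the
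algebra $q(H_n)$ is infinite-dimensional for almost all $n$, so it contains $n$
orthogonal non-zero positive elements. In this case choose a positive
$f_n\in H_n$ such that the support of $q(f_n)$ is non-zero and has $\phi$-value
at most $1/n$. In both cases $(x_n-\ep)_+\prec f_n$ for almost all $n$. So there
are $y_n\in D_k$ with
$$y_n^*y_n=(x_n-2\ep)_+,\qquad y_ny_n^*\in\ol{f_nD_kf_n}.$$
We have $\phi(q(y_ny_n^*))\to0$, by the trace property or by the choice of
$f_n$. Hence $y=(y_n)\in J_{k+1}$. Since $y^*y=(x-2\ep)_+$ and
$yy^*\le c^{-1}\|y\|^2e$, we get $x\precsim e$.

In general, there are orthogonal non-zero projections $p_1,p_2$ in
$\ol{q(e)\cM q(e)}$ with $q(x)\precsim p_1$. Lift them to orthogonal positive
elements $e_1,e_2\in\ol{eD_{k+1}e}$. By \cite[Lemma 4.12]{KR}, for each $\ep>0$
there is a positive $z\in J_{k+1}$ with $(x-\ep)_+\precsim e_1\oplus z$. By the
first case $z\precsim e_2$. Thus $x\precsim e_1+e_2\precsim e$.
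\end{proof}

By a \emph{lift} of $A$ to $D_k$ we mean a unital $J_k$-nuclear *-homomorphism
$\varphi\colon A\to D_k$ such that $q\varphi$ is the inclusion
$\iota\colon A\to\cM$.

\begin{proposition}\label{prop:lifts}
Let $A$ and $B$ be admissible.
\begin{enumerate}
\item For each normalized $\kappa\in KK(A,B)$ there is a lift $\varphi$ of $A$
to $D_1$ with $[\varphi]=j_*\kappa$.
\item For each lift $\varphi$ to $D_1$ and each $\rho\in KK^1(A,\cM)$ there is a
lift $\psi$ with $[\psi,\varphi]=\partial\rho$.
\item If $\psi,\varphi$ are lifts to $D_k$ and $[\psi,\varphi]=0$ in
$KK(A,J_k)$, then they are approximately unitarily equivalent by unitaries in
$1+J_k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $D=M_2(D_k)$ and $J=M_2(J_k)$. We claim that the three conclusions of
Theorem \ref{thm:KK} hold for $J$-nuclear *-homomorphisms $A\to D$ that lift
$\iota\oplus0\colon A\to M_2(\cM)$. By Lemma \ref{lem:Jnuc}, the map
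$\iota\oplus0$ has the $J$-nuclear c.p.\ lift $s'=\pi_1s|_A\oplus0$.

Start from any separable subalgebra of $D$, and repeatedly adjoin countably many
elements that witness Cuntz subequivalences and nuclear approximations. We
obtain a separable unital $E\subseteq D$, with $I=E\cap J\ne0$, that has two
properties. First, $s'$ and the given *-homomorphisms take values in $E$ and are
$I$-nuclear. Second, $x\precsim e$ in $E$ for all positive $x\in I$ and
$e\in E\setminus I$. (At each stage it suffices to treat countable dense sets of
elements $x$ and $e$, and the elements $(e-c)_+\notin J$ with $c$ rational.) By
taking $E$ large, the $KK$-classes and relations in question already occur over
$I$.

Let $e\in E\setminus I$. The second property shows that $\ol{eIe^*}$ is full in
$I$. If $x,x'\in\ol{eIe^*}$ are positive and $x'x=x$, then $x$ is subequivalent
to $(1-x')ee^*(1-x')$, which lies in $\ol{eEe^*}$ and is orthogonal to $x$. So
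$\ol{eIe^*}$ is stable, by the criterion of \cite{HR}. It follows that $I$ is
stable and essential in $E$, and that $I\subseteq E$ is purely large. Theorem
\ref{thm:KK} now applies, and the *-homomorphisms $\psi$ that it produces take
values in $E$. They are $J$-nuclear, because $\psi$ is the limit of
$$h^{1/2}\psi(\cdot)h^{1/2}+(1-h)^{1/2}s'(\cdot)(1-h)^{1/2}$$
along a quasicentral approximate unit $h$ of $I$. This proves the claim. The
same argument applies with $\C1$ in place of $A$.

Suppose that $\psi\colon A\to D$ is such a *-homomorphism and that
$[\psi(1)]=[1\oplus0]$ in $K_0(D)$. As $K_1(\cM)=0$, the map $K_0(J)\to K_0(D)$
is injective. By the claim for $\C1$, the projections $\psi(1)$ and $1\oplus0$
are approximately, and hence exactly, conjugate by a unitary in $1+J$. This
conjugation changes no $KK$-class, and it turns $\psi$ into a lift to the corner
$D_k$. Part (2) follows.

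(1) The group $K_0(\cM)$ is $0$ or $\R$, and $K_1(\cM)=0$. By the UCT,
$KK(A,\cM)=\operatorname{Hom}(K_0(A),K_0(\cM))$. As $\kappa$ is normalized,
$[\iota]=q_*j_*\kappa$. Thus $\partial[\iota]=0$, and $\iota\oplus0$ lifts to a
$J$-nuclear *-homomorphism $\varphi'$. By \eqref{eq:six}, the difference
$j_*\kappa-[\varphi']$ comes from $KK(A,J_1)$. So we may replace $\varphi'$ by a
*-homomorphism of class $j_*\kappa$, and then apply the previous paragraph.

(3) The unitaries that take $\varphi\oplus0$ approximately to $\psi\oplus0$
asymptotically commute with $1\oplus0$. Use the unitary parts of their upper
left entries.
\end{proof}

\begin{proposition}\label{prop:descent}
Let $\varphi$ be a lift of $A$ to $D_1(B)$ with $[\varphi]\in j_*KK(A,B)$. Then
there are unitaries $U_k\in D_1$ and $v\in\cM$ such that $vAv^*\subseteq B$,
$q(U_k)\to v$ *-strongly, and $U_k\varphi(a)U_k^*\to j(vav^*)$ in norm for all
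$a\in A$.
\end{proposition}

\begin{proof}
The maps $\pi_i\varphi$ are lifts, by Lemma \ref{lem:Jnuc}. The two lifts to
$D_2$ have the same class in $KK(A,D_2)$. So
$[\pi_1\varphi,\pi_2\varphi]=\partial\rho$ in $KK(A,J_2)$, for some $\rho$.
Apply $\pi_{12},\pi_{23},\pi_{13}$ and use the naturality of $\partial$. In
$KK(A,J_3)$ we get
$$[\pi_1\varphi,\pi_2\varphi]=[\pi_2\varphi,\pi_3\varphi]
=[\pi_1\varphi,\pi_3\varphi]=\partial\rho .$$
The third class is the sum of the first two, so all of them vanish.

Fix a finite set $F\subseteq A$ and $\ep>0$, and write
$\varphi(a)=(\varphi_n(a))_n$. By Proposition \ref{prop:lifts}(3), some unitary
of $D_3$ conjugates $\pi_2\varphi(a)$ to within $\ep$ of $\pi_1\varphi(a)$ for
$a\in F$. Freeze the first index at a suitable value $n$. This gives a unitary
$(u'_m)_m\in D_2$, with each $u'_m\in D_1$ unitary, such that
$$\lim_{m\to\omega}\|u'_m\varphi_m(a)u_m'^*-\varphi_n(a)\|<\ep\qquad(a\in F).$$
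Replace each $u'_m$ by one of its coordinates, a unitary of $B$ within $1/m$ of
$q(u'_m)$ in $\|\cdot\|_\phi$, in such a way that the inequality persists. The
resulting sequence is a unitary $u\in D_1$, and $u\varphi(a)u^*$ is within $\ep$
of $j(B)$ for $a\in F$.

Now take increasing finite sets $F_k$ with dense union in $A$. Choose unitaries
$u_k\in D_1$ and maps $g_k\colon F_k\to B$ with
$\|u_k\varphi(a)u_k^*-g_k(a)\|<2^{-k}$ for $a\in F_k$. We define unitaries
$w_k\in B$ inductively, with $w_1=1$, and put $U_k=w_ku_k$. The unitary
$z=U_ku_{k+1}^*$ satisfies
$$\|zg_{k+1}(a)z^*-w_kg_k(a)w_k^*\|<2^{1-k}\qquad(a\in F_k).$$
Let $w_{k+1}$ be a coordinate of $z$ that satisfies the same inequalities and
also $\|w_{k+1}q(u_{k+1})-q(U_k)\|_\phi<2^{-k}$. Then $q(U_k)$ converges to a
unitary $v$, and $U_k\varphi(a)U_k^*$ converges in norm to an element of $j(B)$.
Applying $q$ identifies this element as $j(vav^*)$.
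\end{proof}

\noindent{\it Proof of Theorem \ref{thm:conj}.}
Lift $\gamma$ to $KK(A,B)$, and apply Propositions \ref{prop:lifts}(1) and
\ref{prop:descent}. We get a unitary $v$ with $vAv^*\subseteq B$ and
$K_*(j\circ\Ad v)=K_*(j)\gamma$. The map $K_*(j)$ is injective, since
$K_*(B)\to K_*(B_\omega)$ is. Replacing $A$ by $vAv^*$, we may thus assume that
$A\subseteq B$ and that the inclusion $i$ induces $\gamma$.

Let $\cU(A,B)$ be the set of unitaries $v\in\cM$ with $vAv^*\subseteq B$. Write
$v\sim v'$ in $\cU(A,B)$ if there are unitaries $w_k\in B$ such that
$w_kv\to v'$ *-strongly and $\Ad(w_kv)\to\Ad v'$ in point-norm on $A$. This is an
equivalence relation. It is compatible with the products
$\cU(B,B')\times\cU(A,B)\to\cU(A,B')$.

\medskip

\noindent{\it Claim:} If $A\subseteq B$ are admissible and the inclusion $i$ is
an isomorphism on K-theory, there is $v\in\cU(B,A)$ with $v\sim1$ in $\cU(B,B)$.

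\medskip

\noindent{\it Proof of the Claim.} By the UCT, $[i]$ is invertible. Take a lift
$\psi'$ of $B$ to $D_1(A)$ of class $j_*[i]^{-1}$. By Lemma \ref{lem:Jnuc}, both
$\psi'$ and $j$ are lifts of $B$ to $D_1(B)$, and they have the same class
there. So $[\psi',j]=\partial\rho$ in $KK(B,J_1(B))$ for some $\rho$. Choose a
lift $\psi$ to $D_1(A)$ with $[\psi,\psi']=-\partial\rho$ in $KK(B,J_1(A))$. Then
$[\psi]=[\psi']$, and $[\psi,j]=0$ in $KK(B,J_1(B))$ by naturality. Hence
$\psi=\lim\Ad z_k\circ j$ for unitaries $z_k\in1+J_1(B)$. Apply Proposition
\ref{prop:descent} to $\psi$, obtaining $U_k$ and $v\in\cU(B,A)$. Suitable
coordinates of the unitaries $U_kz_k$ show that $v\sim1$ in $\cU(B,B)$. \qed

\medskip

Take $v$ as in the Claim. The inclusion $vBv^*\subseteq A$ is again an
isomorphism on K-theory. So there is $v'\in\cU(A,vBv^*)$ with $v'\sim1$ in
$\cU(A,A)$. Put $t=v^*v'\in\cU(A,B)$. Then $t\sim vt=v'\sim1$ in $\cU(A,B)$.
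Multiplying by $v\in\cU(B,A)$, we obtain $v\sim vt=v'\sim1$ in $\cU(A,A)$.

Thus there are unitaries $w_k\in B$ and $w'_k\in A$, both converging *-strongly
to $v$, such that $\Ad w_k\to\Ad v$ on $B$ and $\Ad w'_k\to\Ad v$ on $A$. The
unitaries $y_k=w_k^*w'_k\in B$ tend *-strongly to $1$. They satisfy
$$\|y_kay_k^*-a\|\to0\quad(a\in A),\qquad
\operatorname{dist}(y_k^*by_k,A)\to0\quad(b\in B).$$
By the one-sided intertwining argument \cite[Proposition 2.3.5]{Ro}, the maps
$\Ad(y_{k_1}\cdots y_{k_n})$ converge on $A$ to an isomorphism $A\to B$,
provided that each $k_n$ is large enough in terms of its predecessors. We can
also arrange that the products converge *-strongly to a unitary, which then
implements this isomorphism. The isomorphism is approximately unitarily
equivalent to $i$, so it induces $\gamma$. \qed

\section{Finite amalgams}\label{sect:amalgams}

Let $(A,\Phi)=\ast_{A_0}(A_i,\Phi_i)$, $1\le i\le m$, be a finite amalgam with
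completion $\cM$. Let $\phi$ be the composition of $\Phi$ with a faithful state
of $A_0$. The purpose of this section is to prove the following result.

\begin{theorem}\label{thm:amalgam}
The C*-algebra $A$ is nuclear modulo $\cM$.
\end{theorem}

Let $Q$ be the tracial von Neumann algebra generated by the semicircular system
$s(f)$, $f\in L^2([0,1],\R^m)$. For an interval $I$, let $Q_I$ be generated by
those $s(f)$ with $f$ supported in $I$. In this section we put
$$\cN=\cM\ast_{A_0}(A_0\otimes Q),\qquad \cN_t=\cM\vee Q_{[0,t]} .$$
We keep the letters $\Phi$ and $\phi$ for their extensions to $\cN$, and we let
$E_t\colon\cN\to\cN_t$ be the $\phi$-preserving expectation. Note that
$\cN_0=\cM$, and that $\cN_{t'}=\cN_t\ast_{A_0}(A_0\otimes Q_{[t,t']})$ for
$t<t'$. Let $\Omega\in L^2(\cN,\phi)$ be the cyclic vector and $J$ the modular
conjugation. The vector functional of $\xi$ is denoted by $\omega_\xi$.

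Let $\cA$ be the *-algebra generated by the $A_i$. It is spanned by its
unitaries. Let $\cP$ be the *-algebra generated by $\cA$ and all $s(f)$. Both
are spanned by eigenvectors of the modular group, so $\cP\Omega=J\cP\Omega$.
Also $E_0(\cP)=\cA$.

For $d\in\cP$, the map $t\mapsto E_t(d)$ is norm continuous. Indeed, for $t<t'$,
remove $[t,t']$ from the supports of the functions $f$ that occur in $d$. The
resulting element $d'$ is close to $d$ when $t'-t$ is small, and
$E_{t'}(d')=E_t(d')$ by freeness.

We call a functional on $\cN$ \emph{regular} if it has the form
$\sigma(x)=\langle xJdJ\Omega,\Omega\rangle$, where the \emph{density} $d\in\cP$
is positive and invertible in $\cN$. Then $\sigma$ lies between two positive
multiples of $\phi$, and $\sigma E_t$ has density $E_t(d)$. For $K\ge0$ and a
unitary $u\in\cA$ put
$$\bar\sigma=\sigma E_0,\qquad \sigma_K=\sigma+K\bar\sigma,\qquad
\sigma^u=\sigma(u^*\cdot u).$$
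These functionals are regular if $\sigma$ is. So is $\omega_\xi+\delta\phi$, for
$\xi\in\cP\Omega$ and $\delta>0$.

\medskip

Let $S(\psi\|\chi)$ be Araki's relative entropy of positive normal functionals.
For matrices it is $\operatorname{Tr}\psi(\log\psi-\log\chi)$. We use its
standard properties \cite[Chapter 5]{OP}. It is homogeneous and jointly
subadditive, it is decreasing in $\chi$, and it decreases under restriction to
subalgebras. It satisfies Donald's identity
$$S(\psi'\|\chi)+S(\psi''\|\chi)=S(\psi'+\psi''\|\chi)+G(\psi',\psi''),$$
where $G(\psi',\psi'')=S(\psi'\|\psi'+\psi'')+S(\psi''\|\psi'+\psi'')$. Finally,
it satisfies the chain rule $S(\psi\|\chi)=S(\psi\|\psi E)+S(\psi E\|\chi)$, for
a faithful normal expectation $E$ with $\chi E=\chi$. For regular $\sigma$ put
$$H(\sigma)=S(\sigma\|\bar\sigma)=S(\sigma\|\phi)-S(\bar\sigma\|\phi).$$

\begin{lemma}\label{lem:entropy}
Let $\sigma,\sigma',\sigma''$ be regular.
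\begin{enumerate}
\item If $\sigma=\sigma'+\sigma''$, then
$H(\sigma'_K)+H(\sigma''_K)-H(\sigma_K)\le\sigma(1)\log2$ for all $K\ge0$.
\item For each $K\ge1$ there is $\delta_K>0$ with the following property. If
$\sigma(1)\le2$, and some projection $h\in\cN$ has $\sigma(1-h)\le\delta_K$ and
$\bar\sigma(h)\le\delta_K$, then
$$|H(\sigma)-H(\sigma_K)-\sigma(1)\log K|\le3 .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Donald's identity gives
\begin{equation}\label{eq:HG}
H(\sigma')+H(\sigma'')-H(\sigma'+\sigma'')
=G(\sigma',\sigma'')-G(\bar\sigma',\bar\sigma'').
\end{equation}
Monotonicity gives $-(\psi'+\psi'')(1)\log2\le G(\psi',\psi'')\le0$.

(1) By subadditivity,
$G(\sigma'_K,\sigma''_K)\le G(\sigma',\sigma'')+KG(\bar\sigma',\bar\sigma'')$.
So \eqref{eq:HG}, applied to $\sigma'_K$ and $\sigma''_K$, bounds the expression
in (1) by $G(\sigma',\sigma'')-G(\bar\sigma',\bar\sigma'')\le\sigma(1)\log2$.

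(2) Apply \eqref{eq:HG} to $\sigma$ and $K\bar\sigma$. This gives
$$H(\sigma)-H(\sigma_K)=G(\sigma,K\bar\sigma)
+\sigma(1)\big(\log K+(1+K)\log(1+1/K)\big).$$
The function $g(a,b)=a\log\frac a{a+b}+b\log\frac b{a+b}$ is continuous on
$[0,2]\times[0,2K]$ and vanishes on the axes. Restricting to the span of $h$ and
$1-h$, we get
$$0\ge G(\sigma,K\bar\sigma)\ge g\big(\sigma(h),K\bar\sigma(h)\big)
+g\big(\sigma(1-h),K\bar\sigma(1-h)\big)\ge-1$$
if $\delta_K$ is small. Since $0\le(1+K)\log(1+1/K)\le\log4$, the result follows.
\end{proof}

Next we approximate $H$ by a quadratic variational problem. Fix a partition
$0=t_0<\dots<t_l=1$, and put $d\mu(r)=r(1+r)^{-2}dr$ on $(0,\infty)$. Let $Y$ be
the space of families $y=(y_{k,r})$, $1\le k\le l$, where $r\mapsto y_{k,r}$ is a
compactly supported step function with values in
$\cN_{t_k}\cap\ker E_{t_{k-1}}$. For $y\in Y$ define a c.p.\ map $A\to\cN$ by
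$$\Theta_y(a)=\sum_k\int E_{t_{k-1}}\big(y_{k,r}^*\,a\,y_{k,r}
+r\,y_{k,r}\,a\,y_{k,r}^*\big)\,d\mu(r).$$
For a positive normal functional $\sigma$ put
$\|y\|_\sigma^2=\sigma(\Theta_y(1))$ and
$$L_\sigma(y)=2\re\sum_k\int\sigma(y_{k,r})\,d\mu(r),\qquad
I(\sigma)=\sup_{y\in Y}\big(L_\sigma(y)-\|y\|_\sigma^2\big).$$

\begin{lemma}\label{lem:quadratic}
Each $\Theta_y$ is extendible. If $\sigma$ is regular, then $I(\sigma)$ is
finite, and it tends to $H(\sigma)$ as the mesh of the partition tends to $0$.
\end{lemma}

\begin{proof}
Fix $k$ and write $E=E_{t_{k-1}}$. Let $z=\sum_pm_pw_p$ be a finite sum, where
$m_p\in\cN_{t_{k-1}}$ and $w_p$ is a reduced word of
$\cN_{t_{k-1}}\ast_{A_0}(A_0\otimes Q_{[t_{k-1},t_k]})$ that begins in the second
factor. By freeness,
$$E(z^*az)=\sum_{p,p'}E\big(w_p^*\,\Phi(m_p^*am_{p'})\,w_{p'}\big).$$
This map factors through a matrix algebra over $A_0$. Every element of
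$\cN_{t_k}\cap\ker E$ is a bounded *-strong limit of such sums $z$. Hence
$\Theta_y$ is extendible.

Let $\psi$ and $\chi$ be the restrictions of $\sigma$ and $\sigma E$ to
$\cN_{t_k}$. We use the following variant of the formulas in \cite{Ko,LR}:
\begin{equation}\label{eq:kosaki}
S(\psi\|\chi)=\int\sup_{z\in\cN_{t_k}}\big(2\re(\psi-\chi)(z)-\psi(z^*z)
-r\chi(zz^*)\big)\,d\mu(r).
\end{equation}
To prove it, let $\xi$ be the GNS vector of $\psi$ and $\Delta$ the relative
modular operator. Thus $\cN_{t_k}\xi$ is a core for $\Delta^{1/2}$, and
$\langle\Delta^{1/2}z\xi,\Delta^{1/2}x\xi\rangle=\chi(zx^*)$. If $\nu$ is the
spectral measure of $\Delta$ at $\xi$, then
$S(\psi\|\chi)=-\int\log t\,d\nu(t)$, and the supremum in \eqref{eq:kosaki} is
$\int(1-t)^2(1+rt)^{-1}d\nu(t)$. Now \eqref{eq:kosaki} follows from
$$\int\frac{(1-t)^2}{1+rt}\,d\mu(r)=t-1-\log t,\qquad
\int(t-1)\,d\nu(t)=\chi(1)-\psi(1)=0 .$$

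There is $c\ge1$ with $c^{-1}\chi\le\psi\le c\chi$ for all $k$. By the norm
continuity of the densities $E_t(d)$, we can take $c\to1$ as the mesh tends to
$0$. Replacing $\psi(z^*z)$ by $\chi(z^*z)$ in \eqref{eq:kosaki} changes each
supremum by a factor between $c^{-1}$ and $c$. After this replacement, passing
from $z$ to $z-E(z)$ preserves the linear term and decreases the quadratic
terms. So we may restrict to $z\in\ker E$, where $(\psi-\chi)(z)=\sigma(z)$. The
supremum is a finite convex function of $r$, so it is almost attained, uniformly
on compact intervals, by step functions. Summing over $k$ and using the chain
rule, we obtain $c^{-1}H(\sigma)\le I(\sigma)\le cH(\sigma)$.
\end{proof}

The norms $\|\cdot\|_\sigma$ with $\sigma$ regular are equivalent real Hilbert
norms on $Y$. In the completion there is a unique vector $y(\sigma)$ such that
$$L_\sigma(y)-\|y\|^2_\sigma=I(\sigma)-\|y-y(\sigma)\|_\sigma^2$$
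for all $y$. The left side is additive in $\sigma$. So if $\sigma',\sigma''$ are
regular and $\sigma=\sigma'+\sigma''$, then
\begin{equation}\label{eq:pyth}
I(\sigma')+I(\sigma'')-I(\sigma)=\|y(\sigma')-y(\sigma)\|_{\sigma'}^2
+\|y(\sigma'')-y(\sigma)\|_{\sigma''}^2 .
\end{equation}
Since $L_{\bar\sigma}=0$, we have $I(\bar\sigma)=0$ and $y(\bar\sigma)=0$. For a
unitary $u\in\cA$ we have $\|uyu^*\|_{\sigma^u}=\|y\|_\sigma$ and
$y(\sigma^u)=u\,y(\sigma)u^*$.

The next lemma is the key step. Entropy is almost additive, so by
\eqref{eq:pyth} the vector $y(\sigma)$ moves by a bounded amount when $\sigma$ is
conjugated by $u$. On the other hand, this vector is very long when $\sigma$ is
almost singular to $\bar\sigma$. This use of entropy was suggested by its use for
sparse factors of i.i.d.\ processes, by Cs\'oka, Harangi and Vir\'ag \cite{CHV}
and by Fr\c{a}czyk.

\begin{lemma}\label{lem:key}
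Given $n$ and $\ep>0$, there is $\delta>0$ with the following property. Let
$u_1,\dots,u_n\in\cA$ be unitaries, and let $\xi,\xi_1,\dots,\xi_n\in\cP\Omega$
have norm at most $1$. Let $h\in\cN$ be a projection such that
$\|E_0(h)\|<\delta$, and $\|(1-h)\zeta\|<\delta$ for $\zeta=\xi,\xi_i,u_i\xi_i$.
Then there are a partition and $y\in Y$ such that
$$|\langle(\Theta_y(u_i)-u_i)\xi_i,\xi\rangle|<\ep\qquad(1\le i\le n).$$
\end{lemma}

\begin{proof}
The constants implied by $O(\cdot)$ depend only on $n$. Let $W\ge1$, to be
chosen at the end, and put $K=e^W$. Take $\delta\le1$ with
$2\delta\le\min(\delta_K,\delta_{K/2})$.

Let $\Xi$ be the list of the vectors $\xi$, $\xi_i$, $u_i\xi_i$ and
$\frac12(u_i\xi_i+z\xi)$, where $z^4=1$. Let $\Sigma$ be the list of the regular
functionals
$$\delta\phi,\qquad\omega_\zeta+\delta\phi\quad(\zeta\in\Xi),\qquad
(\omega_{\xi_i}+\delta\phi)^{u_i}\quad(1\le i\le n),$$
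and let $\rho$ be their sum. Each $\sigma\in\Sigma$ satisfies the hypotheses of
Lemma \ref{lem:entropy}(2) for $K$ and for $K/2$. Choose the partition so fine
that $|I-H|\le1$ on $\rho_L$, $\sigma_L$ and $(\rho-\sigma)_L$, for all
$\sigma\in\Sigma$ and $L\in\{0,K/2,K\}$. Put
$$\eta(\sigma)=y(\sigma)-y(\sigma_K),\qquad \eta=\eta(\rho).$$

Let $\sigma\in\Sigma$. Apply \eqref{eq:pyth} and Lemma \ref{lem:entropy}(1) to
$\rho_L=\sigma_L+(\rho-\sigma)_L$, for $L=0$ and $L=K$. Since
$\sigma\le\sigma_L$, we get
\begin{equation}\label{eq:stable}
\|\eta-\eta(\sigma)\|_\sigma=O(1).
\end{equation}
Next apply \eqref{eq:pyth} to the decompositions
$\sigma_K=\sigma+K\bar\sigma=\sigma_{K/2}+\frac K2\bar\sigma$. By Lemma
\ref{lem:entropy}(2),
\begin{align*}
\|\eta(\sigma)\|_\sigma^2+K\|y(\sigma_K)\|_{\bar\sigma}^2
&=I(\sigma)-I(\sigma_K)=W\sigma(1)+O(1),\\
\tfrac K2\|y(\sigma_K)\|_{\bar\sigma}^2&\le I(\sigma_{K/2})-I(\sigma_K)=O(1).
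\end{align*}
With \eqref{eq:stable}, this gives $\|\eta\|^2_\sigma=W\sigma(1)+O(W^{1/2})$.
Subtracting the case $\sigma=\delta\phi$, we obtain
$$\|\eta\|_{\omega_\zeta}^2=W\|\zeta\|^2+O(W^{1/2})\qquad(\zeta\in\Xi).$$
For $\sigma=\omega_{\xi_i}+\delta\phi$ and $u=u_i$, equivariance and
\eqref{eq:stable} give
$$\|\eta-u^*\eta u\|_{\omega_{\xi_i}}\le\|\eta-\eta(\sigma)\|_\sigma
+\|\eta(\sigma^u)-\eta\|_{\sigma^u}=O(1).$$

Choose $y\in Y$ close to $W^{-1/2}\eta$. By polarization,
$$\langle\Theta_y(1)u_i\xi_i,\xi\rangle=\langle u_i\xi_i,\xi\rangle+O(W^{-1/2}).$$
With $y'=y-u_i^*yu_i$ we have
$$\Theta_y(u_i)-\Theta_y(1)u_i=\sum_k\int E_{t_{k-1}}\big(y_{k,r}^*u_iy'_{k,r}
+r\,y_{k,r}u_iy_{k,r}'^*\big)\,d\mu(r).$$
The Cauchy--Schwarz inequality now yields
$$|\langle(\Theta_y(u_i)-\Theta_y(1)u_i)\xi_i,\xi\rangle|
\le\|y\|_{\omega_\xi}\|y'\|_{\omega_{\xi_i}}=O(W^{-1/2}).$$
It remains to take $W$ large in terms of $n$ and $\ep$.
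\end{proof}

\noindent{\it Proof of Theorem \ref{thm:amalgam}.}
The algebra $A$ is exact by \cite{Dy04}. We use the deformation of Ioana,
Peterson and Popa \cite{IPP}. Let $s_1,\dots,s_m$ be the semicircular elements
given by the constant coordinate vectors. Let $\alpha_\theta$ be the
$\phi$-preserving automorphism of $\cN$ which fixes $A_0\otimes Q$ and equals
$\Ad\exp(\sqrt{-1}\,\theta s_i)$ on $A_i$. Then $\alpha_\theta(A)$ lies in the
norm closure of $\cP$, and $\|\alpha_\theta(a)-a\|\to0$ as $\theta\to0$, for
$a\in A$.

For $\theta>0$ put $P_\theta=E_0\alpha_\theta|_\cM$. By freeness, $P_\theta$
multiplies each reduced word of length $d$ by $c^d$, where
$c=|\phi(\exp(\sqrt{-1}\,\theta s_1))|^2<1$. The projection onto the span of the
words of length $d$ is normal and of finite rank. Its norm grows at most
linearly in $d$, by \cite[Sections 3 and 5]{RX}. So $P_\theta$ is a norm limit of
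normal finite rank maps into $A$. In particular $P_\theta(\cM)\subseteq A$, and
$P_\theta$ sends bounded strongly null sequences to norm null sequences. The
maps $P_{1/n}$ preserve $\phi$ and converge to the identity on $A$, so they
satisfy (N1).

\medskip

For (N2) we may assume that $F$ consists of unitaries $u_1=1,u_2,\dots,u_n$ of
$\cA$. Let $\ep>0$, and let $\delta$ be given by Lemma \ref{lem:key} for $n$ and
$\ep/8n$. Fix $\theta>0$ with
$\|\alpha_\theta(u_i)-u_i\|<\min(\delta/2,\ep/8n)$ for all $i$. For a projection
$p\in\cM$, let $p'$ be the spectral projection of $\sum u_ipu_i^*$ for
$(\delta^2/4,\infty)$, and put $h=\alpha_\theta(p')$. Then
$\|(1-p')u_ip\|\le\delta/2$, and $p'\to0$ strongly as $\phi(p)\to0$. So whenever
$\phi(p)$ is small enough,
\begin{equation}\label{eq:h}
\|E_0(h)\|=\|P_\theta(p')\|<\delta,\qquad\|(1-h)u_i\alpha_\theta(p)\|<\delta .
\end{equation}
Fix such a $p$, and suppose that no extendible $\Theta\colon A\to\cM$ has
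$\|\Theta(u_i)-pu_ip\|\le\ep$ for all $i$.

The tuples $(\Theta(u_i))_i$, with $\Theta$ extendible, form a convex cone in
$\cM^n$. Since $u_1=1$, the Krein--\v Smulian theorem shows that it is
ultraweakly closed. By the Hahn--Banach theorem there are $f_i\in\cM_*$ with
$\sum\|f_i\|\le1$ such that
$$\re\sum f_i(pu_ip)<-\ep,\qquad
\re\sum f_i(\Theta(u_i))\ge0\quad\text{for all extendible }\Theta .$$
We may replace $f_i$ by $f_i(p\cdot p)$. Decompose each $f_i$ into four positive
functionals supported under $p$. The sum of all of them is $2\omega_\xi$, for
some $\xi\in pL^2(\cM)$ with $\|\xi\|\le1$. Hence
$f_i=4\langle\,\cdot\,c_i\xi,\xi\rangle$, where the $c_i\in\cM'$ are
contractions supported on $\ol{\cM\xi}$. We claim that
\begin{equation}\label{eq:witness}
\re\sum\langle u_ic_i\xi,\xi\rangle<-\ep/4,\qquad
\re\sum u_i\otimes c_i\ge0\ \text{ in }A\otimes_{\min}\cM' .
\end{equation}
Only the second inequality needs proof. Its value on a vector
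$\sum_k\zeta_k\otimes m_k\xi$, with $m_k\in\cM$, is
$\frac14\re\sum f_i(\Theta(u_i))$ for the extendible map
$\Theta(a)=\sum_{k,k'}\langle a\zeta_k,\zeta_{k'}\rangle m_{k'}^*m_k$.

Write $c_i=Jb_iJ$ with $b_i\in\cM$. Applying one of the maps in (N1) to the
$b_i$, we may assume that $b_i\in A$ and keep \eqref{eq:witness}. Let $V$ be the
canonical unitary on $L^2(\cN)$ that implements $\alpha_\theta$. It commutes
with $J$. Put $\xi'=V\xi$ and $c'_i=J\alpha_\theta(b_i)J\in\cN'$. By the choice
of $\theta$,
\begin{equation}\label{eq:witness2}
\re\sum\langle u_ic'_i\xi',\xi'\rangle<-\ep/8,\qquad
\re\sum u_i\otimes c'_i\ge0 .
\end{equation}
Since $\xi'=\alpha_\theta(p)\xi'$, it follows from \eqref{eq:h} that
$\|(1-h)\zeta\|<\delta$ for $\zeta=\xi',c'_i\xi',u_ic'_i\xi'$. By a small norm
perturbation we may also assume that $\xi'\in\cP\Omega$ and $c'_i\in J\cP J$.
Here the positivity in \eqref{eq:witness2} is restored by adding a small scalar
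to $c'_1$ and rescaling.

Let $y$ be given by Lemma \ref{lem:key} for the vectors $\xi'$ and
$\xi_i=c'_i\xi'$. The map $\Theta_y$ is nuclear, so the second part of
\eqref{eq:witness2} gives
$\re\sum\langle\Theta_y(u_i)c'_i\xi',\xi'\rangle\ge0$. Therefore
$\re\sum\langle u_ic'_i\xi',\xi'\rangle>-\ep/8$. This contradicts the first
part, and (N2) is proved. \qed

\medskip

\noindent{\it Proof of Theorem \ref{thm:main}.}
By \cite{FG}, the suspension of a reduced amalgamated free product
$B_1\ast_{A_0}B_2$ with faithful expectations is $KK$-equivalent to the mapping
cone of $A_0\to B_1\oplus B_2$. By induction, finite amalgams and their full
corners satisfy the UCT. Theorem \ref{thm:amalgam} now shows that $\theta(A)$ and
$B$ are admissible subalgebras of the completion of $B$. Apply Theorem
\ref{thm:conj} to them. The converse is Proposition \ref{prop:rigid}. \qed

\section{Purely infinite simple reduced graph C*-algebras}\label{sect:graphs}

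For a non-trivial countable subgroup $\Lambda$ of $\R_+^*$, let $T_\Lambda$ be
the almost periodic free Araki--Woods factor of Shlyakhtenko \cite{Sh97}. It is
a non-injective type III factor, and it determines $\Lambda$. We write
$T_\lambda$ when $\Lambda=\lambda^\Z$.

Let $\psi_\lambda$ be the state on $B(\ell^2)$ with eigenvalues
$(1-\lambda)\lambda^k$, $k\ge0$. We need the following result, see \cite{Sh97}
and \cite[Theorem 3.13]{HN}. Consider the free product of one or more copies of
$(B(\ell^2),\psi_\lambda)$ with an interpolated free group factor, with
$L^\infty[0,1]$, or with $L^\infty[0,1]\oplus\C$. This free product is isomorphic
to $T_\lambda$.

\begin{proposition}\label{prop:AW}
Let $(E,C)$ be a one-relator separated graph satisfying \eqref{eq:pi}, and put
$\lambda=M/N$. Then the completion $\cM$ of $\Cred(E,C)$ is isomorphic to
$T_\lambda$.
\end{proposition}

\begin{proof}
As explained in \cite[Section 4]{Ara}, $\Cred(E,C)$ is the reduced free product
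of $A_X=\prod M_{s_i+1}(\C)$ and $A_Y=\prod M_{r_i+1}(\C)$ over the span of the
vertices. Define a state $\phi$ on $v\cM v$ by $\Phi(x)=\phi(x)v$. It restricts
to the traces on $vA_Xv=\prod M_{s_i}(\C)$ and $vA_Yv=\prod M_{r_i}(\C)$ which
give the minimal projections the values $1/N$ and $1/M$. These two algebras are
free. Let $\cB$ be the von Neumann algebra that they generate, and let
$n_X\le N$ and $n_Y\le M$ be their numbers of simple summands. Since
$1/M+1/N<1$, Dykema's computation \cite{Dy93} shows that $\cB$ is the
interpolated free group factor with parameter $2-n_X/N^2-n_Y/M^2$.

Put $I=\{i: r_is_i>0\}$. For $i\in I$ choose edges $\alpha_i\in X$ and
$\beta_i\in Y$ with range $w_i$. Put $z_i=\beta_i\alpha_i^*$, $p_i=z_i^*z_i$ and
$q_i=z_iz_i^*$. Then $p_i,q_i\in\cB$ have traces $1/N$ and $1/M$, and $v\cM v$ is
generated by $\cB$ and the $z_i$.

\medskip

\noindent{\it Claim:} Let $x=b_0x_1b_1\cdots x_kb_k$, with $k\ge1$, $b_l\in\cB$
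and $x_l\in\{z_i,z_i^*:i\in I\}$. Assume that $\phi(q_ib_l)=0$ whenever
$z_i^*b_lz_i$ occurs, and that $\phi(p_ib_l)=0$ whenever $z_ib_lz_i^*$ occurs.
Then $\phi(x)=0$.

\medskip

\noindent{\it Proof of the Claim.} By normality, we may take the $b_l$ in the
algebraic free product. Write $x_l=e_lf_l^*$, where one of the edges $e_l,f_l$
lies in $X$ and the other in $Y$. Then
$$x=(b_0e_1)(f_1^*b_1e_2)\cdots(f_k^*b_k).$$
Consider a block $f^*be$, where $b$ is $v$ or a reduced word. The elements of
$w_iA_Xv$ and $w_iA_Yv$ have expectation zero. So the block is a reduced word
that begins in the factor of $f$ and ends in the factor of $e$, unless $f$, $b$
and $e$ all lie in the same factor. In that case it is zero if $f\ne e$, and it
is $\phi(ee^*b)\phi(ee^*)^{-1}e^*e$ if $f=e$. By linearity and the hypothesis,
these scalar terms vanish in each inner block of $x$. The two outer blocks are
also combinations of reduced words, which end in the factor of $e_1$ and begin
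in the factor of $f_k$ respectively. Thus $x$ is a linear combination of reduced
words. \qed

\medskip

Let $q\in\cB$ be a projection of trace $1/M$. By the compression formula
\cite{Dy94}, $q\cB q\cong L(\F_t)$ with $t=1+M^2-n_X\lambda^2-n_Y$. Put
$t'=t-2|I|\lambda(1-\lambda)$. As $|I|\le n_Y\le M$ and $n_X\lambda\le M$, we
have
$$t'\ge1+M(M-1-3\lambda+2\lambda^2).$$
So $t'\ge1$ if $M\ge3$ or $\lambda\le1/2$. In the remaining case $(M,N)=(2,3)$,
one finds $t'\ge1$ unless $|I|=2$ and $n_X=3$, when $t'=7/9$. Let $\cB_0$ be
$L(\F_{t'})$ if $t'\ge1$, where $L(\F_1)=L^\infty[0,1]$. In the exceptional case
let $\cB_0=L^\infty[0,1]\oplus\C$, with an atom of mass $\sqrt2/3$. By
\cite{Dy93}, in all cases $q\cB q$ is freely generated by a copy of $\cB_0$ and
by projections $p'_i$, $i\in I$, of normalized trace $\lambda$.

Since $\cB$ is a factor, we can multiply $z_i$ on both sides by partial
isometries of $\cB$ so as to make $q_i=q$ and $p_i=p'_i$. This preserves the
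Claim, because $\phi$ is a trace on $\cB$. Now $S_i=z_i^*$ is an isometry of
$q\cM q$ with range projection $p_i$, and $q\cM q$ is generated by $\cB_0$ and
the $S_i$. Normalize $\phi$ on $q\cM q$, and put $p_i^{\rm o}=p_i-\lambda q$. The
*-algebra generated by $S_i$ is spanned by $q$ and the elements
$$S_i^a,\quad S_i^{*a}\quad(a\ge1),\qquad S_i^ap_i^{\rm o}S_i^{*b}\quad(a,b\ge0).$$
By the Claim, $\phi$ vanishes on the latter. Hence
$\phi(S_i^aS_i^{*b})=\delta_{a,b}\lambda^a$, and $S_i$ generates
$(B(\ell^2),\psi_\lambda)$.

Consider an alternating product of such elements and of centered elements of
$\cB_0$. If no $S_i$ or $S_i^*$ occurs in it, $\phi$ vanishes on it by freeness
in $q\cB q$. Otherwise it is a word as in the Claim. In an occurrence of
$S_ibS_i^*$, the coefficient $b$ is a reduced word in $q\cB q$, so $\phi(b)=0$.
In an occurrence of $S_i^*bS_i$, it is a reduced word that does not begin with
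$p_i^{\rm o}$, so $\phi(p_ib)=0$. By the Claim, $\cB_0$ and the $S_i$ are *-free.
Therefore $q\cM q\cong T_\lambda$. The projection $q$ has full central support
in $\cM$, and $T_\lambda$ is of type III, so $\cM\cong T_\lambda$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:graphs}.}
Both algebras are finite amalgams, and they are purely infinite simple by
\cite{Ara}. They have the K-theory of the full graph C*-algebras, by
\cite{Has,FG}. This is computed in \cite[Theorem 5.2]{AG}, and is as stated in
the introduction. Now combine Theorem \ref{thm:main} with Proposition
\ref{prop:AW}. \qed

\begin{example}
Consider the presentations
$$\langle a,b\mid 2a=3a+b\rangle\qquad\text{and}\qquad
\langle a,b\mid a+3b=2a+6b\rangle .$$
For both of them $\lambda=1/2$ and $(K_0,[1])\cong(\Z,2)$. So their reduced graph
C*-algebras are isomorphic.
\end{example}

Let $(E(m,n),C(m,n))$ be the graph of $\langle a\mid ma=na\rangle$. Its reduced
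C*-algebra is Morita equivalent to $U^{\rm nc}_{(m,n),{\rm red}}$, by
\cite[Section 6]{AG}.

\begin{corollary}\label{cor:mn}
The C*-algebras $\Cred(E(m,n),C(m,n))$, $2\le m<n$, are pairwise not stably
isomorphic.
\end{corollary}

\begin{proof}
If two of them are stably isomorphic, then one is isomorphic to a corner of the
other, by pure infiniteness. Propositions \ref{prop:rigid} and \ref{prop:AW}
show that they have the same ratio $m/n$. The order of $K_0$ is $n-m$.
\end{proof}

Theorem \ref{thm:main} gives an equally explicit answer for ordinary free
products.

\begin{corollary}
Consider the purely infinite simple C*-algebras of the form
$(A_1,\phi_1)\ast(A_2,\phi_2)$, with $A_i$ finite-dimensional and $\phi_i$
faithful. They are classified by $(K_0,[1])$ together with the subgroup
$\Lambda\subseteq\R_+^*$ generated by the eigenvalues of the modular operators
of $\phi_1$ and $\phi_2$.
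\end{corollary}

\begin{proof}
The two states are not both traces. By \cite{HN}, the completion is the direct
sum of $T_\Lambda$ and a finite-dimensional algebra. The latter is zero by pure
infiniteness. Also $K_1=0$, by \cite{FG}. Apply Theorem \ref{thm:main}.
\end{proof}

\section{The finite case}\label{sect:finite}

Case (b) of Theorem \ref{thm:main} applies to a tracial reduced graph C*-algebra
once factoriality and strict comparison are known. We do not study these two
hypotheses here. We record the consequence for the separated graph with one
vertex and $n$ singleton sets of edges, whose reduced C*-algebra is
$C^*_r(\F_n)$. An automorphism of this algebra preserves the unique trace, so it
extends to $L(\F_n)$. It also acts on $K_1(C^*_r(\F_n))=\Z^n$.

\begin{corollary}\label{cor:free}
For $2\le n<\infty$, the natural homomorphism
$$\Aut(C^*_r(\F_n))\longrightarrow\Out(L(\F_n))\times GL_n(\Z)$$
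is surjective.
\end{corollary}

\begin{proof}
The algebra $M_2(C_r^*(\F_n))$ is the reduced free product of $n+1$ copies of
$M_2(\C)$ over the diagonal. So $C^*_r(\F_n)$ is a full corner of a finite
amalgam, with completion $L(\F_n)$. It has strict comparison by \cite{AGKP}.
Apply Theorem \ref{thm:main}(b) with an arbitrary automorphism $\theta$ of
$L(\F_n)$, and with $\gamma$ trivial on $K_0$ and arbitrary on $K_1$.
\end{proof}

In particular, every element of $GL_n(\Z)$ is induced on $K_1$ by a unitary of
$L(\F_n)$ that normalizes $C^*_r(\F_n)$.

\end{document}
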